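\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,enumerate}
\newtheorem{Lem}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Assume}{Assumption}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\pf}{\medskip\noindent{\it Proof:}\;}
\newcommand{\epf}{$\hfill\Box$\medskip}
\begin{document}

\begin{center}
{\bf\Large Rigidity of Inclusions with Infinitely Many Non-Scattering Wave Numbers}
\end{center}

\noindent
Claude. Autonomous unpublished manuscript

\begin{abstract}
We consider time-harmonic scattering by a bounded inclusion of constant index of refraction in $\R^n$, $n\geq2$. We show that a smooth inclusion which fails to scatter, at infinitely many wave numbers, the Herglotz wave with a fixed smooth density of full support is a ball. The centre of the wave is assumed not to lie on the boundary. We also show that every Lipschitz inclusion scatters all plane waves at all but finitely many wave numbers. Finiteness theorems of this kind were known in the plane, for convex inclusions or for perturbations of a disc. The proof treats the amplitude as a semi-classical Fourier integral operator and needs no convexity or non-degeneracy assumption.
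\end{abstract}

\section{Introduction and Statement of Results}

We study the wave numbers at which a homogeneous inclusion is invisible to a given incident wave. Let $\Omega\subset\R^n$, $n\geq2$, be a non-empty bounded open set with $\R^n\setminus\overline\Omega$ connected. Its boundary $\Gamma$ is $C^\infty$ unless we say otherwise. Its index of refraction is a constant $N>0$, $N\neq1$.

An incident wave at wave number $k>0$ is a non-zero solution of $(\Delta+k^2)v=0$ near $\overline\Omega$. The scattered wave is the outgoing solution $u^s\in H^2_{loc}(\R^n)$ of
\begin{equation}\label{scat}
\left(\Delta+k^2+k^2(N^2-1)1_\Omega\right)u^s=-k^2(N^2-1)1_\Omega v.
\end{equation}
We call $v$ \emph{non-scattering} if the scattering amplitude of $u^s$ vanishes identically. By Rellich's lemma and unique continuation this means that $u^s=0$ outside $\Omega$. We prove that a sequence of plane or spherical waves with $k\to\infty$ can be non-scattering only if $\Omega$ is a ball and the waves are centred at its centre.

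\subsection{A Survey of Earlier Results}\label{ssurvey}

The Herglotz wave with density $g\in L^2(\Sp)$ is
\begin{equation}\label{herg}
v(x)=\int_{\Sp}e^{ik\langle\theta,x\rangle}g(\theta)\,d\theta.
\end{equation}
If $\Omega$ is a ball centred at the origin and $g$ is a spherical harmonic, separation of variables shows that \eqref{herg} is non-scattering for infinitely many $k$; see Colton and Monk \cite{CM}. The question is whether other shapes can behave in this way. Cakoni and Vogelius \cite{CV2} give a recent survey.

A wave number which admits a non-scattering wave is an interior transmission eigenvalue. We shall use the following fact from \cite{CCH}.
\begin{enumerate}
\item[(D)] If $\Gamma$ is Lipschitz, there are finitely many transmission eigenvalues in each interval $(0,k_0]$.
\end{enumerate}
Every inclusion has infinitely many transmission eigenvalues, so their theory does not answer the question.

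Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} proved that right-angled corners scatter every incident wave. Cakoni and Vogelius \cite{CV1} and Salo and Shahgholian \cite{SS} then used free boundary methods to obtain the following result, which we shall also use.
\begin{enumerate}
\item[(R)] If $\Gamma$ is Lipschitz, $v$ is non-scattering, $x_0\in\Gamma$ and $v(x_0)\neq0$, then $\Gamma$ is real analytic near $x_0$.
\end{enumerate}
This gives no information about analytic boundaries. Hovsepyan and Vogelius \cite{HV} study certain analytic shapes in the plane by complex methods.

The closest work is that of Vogelius and Xiao \cite{VX1}, who take $n=2$. They prove that a smooth strictly convex inclusion scatters a plane wave of fixed direction at all but finitely many wave numbers. They also prove finiteness for Herglotz waves of fixed density when the inclusion is a proper ellipse close to a disc. In \cite{VX2} they treat more general perturbations of a disc. Their method is stationary phase. To our knowledge the finiteness problem has remained open for general shapes.

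There is a parallel in the Pompeiu problem. Berenstein \cite{Be} and Berenstein and Yang \cite{BY} proved that a domain with connected boundary is a ball if it has infinitely many Neumann eigenfunctions which are constant on the boundary.

Our method comes from Alexandrova \cite{Al}. She writes the scattering amplitude as the restriction to a sphere of the Fourier transform of a commutator term. She then moves pseudodifferential operators through this restriction, and finds that near a single non-trapped ray the amplitude quantizes the scattering relation. This holds even where the angular density degenerates and stationary phase is unavailable. We apply the same idea near a single chord of $\Omega$, and combine it with the transport of semi-classical measures by the billiard map, as in G\'erard and Leichtnam \cite{GL}.

\subsection{Statement of Main Theorem}

Let $\varphi$ be one of the functions
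\begin{equation}\label{phase}
\varphi(x)=\langle\omega,x\rangle,\quad \omega\in\Sp,\qquad\text{or}\qquad \varphi(x)=|x-z|,\quad z\notin\Gamma .
\end{equation}
On $\Gamma$ we write $\nabla\varphi=p+c\nu$, where $\nu$ is the outward unit normal and $p$ is tangential. We put
\[
Z=\{x\in\Gamma: p(x)=0\},\qquad \Lambda_\pm=\{(x,\pm p(x)):x\in\Gamma\}\subset T^*\Gamma .
\]
Let $h$ run through a sequence tending to $0$, and let $v_h$ be an incident wave at wave number $1/h$. We make two assumptions, in terms recalled in Section \ref{sanal}.

\begin{Assume}\label{a1}
The norms $\|v_h\|_{L^2(\Omega)}$, $\|v_h\|_{L^2(\Gamma)}$ and $\|\partial_\nu v_h\|_{L^2(\Gamma)}$ are $\Oh(h^{-M})$ for some $M$, and
\[
WF_h(v_h|_\Gamma)\cup WF_h(\partial_\nu v_h|_\Gamma)\subset\Lambda_+\cup\Lambda_-.
\]
\end{Assume}

\begin{Assume}\label{a2}
Every point of $Z$ has a neighbourhood $\Gamma_0\subset\Gamma$ on which
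\[
v_h=f_++f_-,\qquad -ih\partial_\nu v_h=c\,(f_+-f_-)+o_{L^2}(1).
\]
Here $f_\pm$ is bounded in $L^2(\Gamma_0)$, has $WF_h(f_\pm)\subset\Lambda_\pm$, and has a semi-classical measure $\mu_\pm$. The projection of $\mu_++\mu_-$ to $\Gamma_0$ gives positive mass to every non-empty open set.
\end{Assume}

The first assumption says that the waves travel along the gradient lines of $\varphi$, in either direction. The second says that no part of the boundary near $Z$ is left dark.

\medskip\noindent
{\bf Main Theorem.}
{\em Suppose that Assumptions \ref{a1} and \ref{a2} hold and that every $v_h$ is non-scattering. Then $\varphi(x)=|x-z|$ and $\Omega$ is a ball with centre $z$.}

\medskip
Two consequences are proved in Section \ref{sappl}.
\begin{itemize}
\item Every Lipschitz inclusion scatters all plane waves, except at finitely many wave numbers (Theorem \ref{tplane}).
\item Let $0\notin\Gamma$, and let $g$ be smooth with $\supp g\cup(-\supp g)=\Sp$. If \eqref{herg} is non-scattering for infinitely many $k$, then $\Omega$ is a ball centred at the origin (Theorem \ref{therg}).
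\end{itemize}
In the second statement the density may also vary with $k$, provided its angular frequency is $o(k)$. We do not treat densities of angular frequency comparable to $k$, densities which vanish on a symmetric open set, or a variable index. In particular, we do not decide whether balls are the only inclusions with infinitely many non-scattering wave numbers when arbitrary incident waves are allowed.

Section \ref{sprel} contains the semi-classical preliminaries and a localized form of the non-scattering condition. The geometry is in Section \ref{sgeom}, where we prove a rigidity statement for the billiard map near a normal chord. The Main Theorem is proved in Section \ref{sproof}, and the applications follow in Section \ref{sappl}.

\subsection{Notation}

We identify $T^*\Gamma$ with $T\Gamma$ by means of the Euclidean metric, and $dS$ is the surface measure. For a vector $\xi$ at a point of $\Gamma$, $\xi^\top$ is its tangential part. We set $\iota(x,\zeta)=(x,-\zeta)$ on $T^*\Gamma$. The oriented line through $x$ with direction $\theta\in\Sp$ is denoted by $[x,\theta]$. The letters $\epsilon$ and $\sigma$ denote signs.

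\section{Preliminaries}\label{sprel}

\subsection{Elements of Semi-Classical Analysis}\label{sanal}

Our reference is \cite{Zw}. A family of distributions $f=f_h$ is tempered if its norm in some Sobolev space is $\Oh(h^{-M})$. On a manifold $Y$, a point of $T^*Y$ lies outside $WF_h(f)$ if $Op_h(\alpha)f=\Oh(h^\infty)$ for all $\alpha\in C_c^\infty(T^*Y)$ supported near it. Points at fibre infinity play no role here. An $L^2$-bounded family has semi-classical measure $\mu$ if
\[
\langle Op_h(\alpha)f,f\rangle\to\int\alpha\,d\mu\qquad\text{for all }\alpha\in C_c^\infty(T^*Y).
\]
In that case $\supp\mu\subset WF_h(f)$.

For a compactly supported distribution $f$ on $\R^n$ we set
\[
\E f(\theta)=\Big(\frac N{2\pi h}\Big)^{\frac{n-1}2}\int e^{-iN\langle\theta,x\rangle/h}f(x)\,dx,\qquad\theta\in\Sp .
\]
We identify the line $[x,\theta]$ with the point $(\theta,-N(x-\langle x,\theta\rangle\theta))$ of $T^*\Sp$. The next lemma describes how $\E$ transfers microlocal information between $\R^n$ and the sphere. It is valid for every $N>0$, including $N=1$.

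\begin{Lem}\label{ltransfer}
Let $\ell$ be an oriented line with direction $\theta$.
\begin{enumerate}[(a)]
\item If $f$ is tempered and supported in a fixed compact set disjoint from $\ell$, then $\ell\notin WF_h(\E f)$.
\item If $f$ is tempered on $\Gamma$ and $(x,N\theta^\top)\notin WF_h(f)$ for all $x\in\ell\cap\Gamma$, then $\ell\notin WF_h(\E(f\,dS))$. Dually, for $g$ tempered on $\Sp$,
\[
WF_h\big((\E^*g)|_\Gamma\big)\subset\{(x,N\theta^\top):[x,\theta]\in WF_h(g)\},
\]
and $\E^*g=\Oh(h^\infty)$ near every point which lies on no line of $WF_h(g)$.
\item Let $x_0\in\Gamma$ and $\langle\theta_0,\nu(x_0)\rangle\neq0$. For $(x,\theta)\in\Gamma\times\Sp$ near $(x_0,\theta_0)$, the map $\varkappa:(x,N\theta^\top)\mapsto[x,\theta]$ is a diffeomorphism. If $b(x,\theta)$ is smooth and supported near $(x_0,\theta_0)$, then
\[
T_bf(\theta)=\E\big(b(\cdot,\theta)f\,dS\big)(\theta)
\]
is uniformly bounded on $L^2$. If $f$ has semi-classical measure $\mu$, then $T_bf$ has measure $\varkappa_*\big(|b|^2|\langle\theta,\nu\rangle|^{-1}\mu\big)$. The same holds for $T_b^*$, with $\varkappa^{-1}$ in place of $\varkappa$.
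\end{enumerate}
\end{Lem}

\pf
For $\alpha\in C_c^\infty(T^*\Sp)$, acting in the variable $\theta$, we have
\[
Op_h(\alpha)e^{-iN\langle\theta,x\rangle/h}=\tilde\alpha(x,\theta;h)e^{-iN\langle\theta,x\rangle/h}.
\]
Here $\tilde\alpha$ is bounded in $C^\infty$, and it is $\Oh(h^\infty)$ in $C^\infty$ away from the set where $[x,\theta]\in\supp\alpha$. Taking $\alpha$ supported near $\ell$ gives (a). It also gives the first part of (b), since $Op_h(\alpha)\E(f\,dS)(\theta)$ tests $f$ only at such points $x$ and at the frequency $N\theta^\top$. The dual statement follows by exchanging the roles of $x$ and $\theta$.

In orthonormal frames, the mixed Hessian of $-N\langle\theta,x\rangle$ on $\Sp\times\Gamma$ has determinant $\pm N^{n-1}\langle\theta,\nu\rangle$. Hence $T_b$ is a semi-classical Fourier integral operator of order zero associated to the graph of $\varkappa$. By Egorov's theorem,
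\[
T_b^*Op_h(\alpha)T_b=Op_h\big(|b|^2|\langle\theta,\nu\rangle|^{-1}\,\alpha\circ\varkappa\big)+\Oh_{L^2\to L^2}(h),
\]
and likewise for $T_bOp_h(\alpha)T_b^*$. This proves (c).
\epf

\subsection{Representation of the Non-Scattering Condition}

For $\chi\in C^\infty(\Gamma)$ we define the partial amplitude
\begin{equation}\label{ampl}
\A_\chi(\theta)=\E\Big(\chi\,\big(N\langle\theta,\nu\rangle v_h-ih\partial_\nu v_h\big)\,dS\Big)(\theta).
\end{equation}
If $v_h$ is non-scattering, then $\A_1=0$ by Green's formula. We need a version of this identity which involves only one chord of a given line.

\begin{Lem}\label{llocal}
Let $v_h$ be non-scattering and satisfy Assumption \ref{a1}, and let $\psi\in C_c^\infty(\R^n)$. Then every line in $WF_h(\A_{\psi|_\Gamma})$ meets $\overline\Omega\cap\supp\nabla\psi$.
\end{Lem}

\pf
Put $k=1/h$. The function $u^s\in H^2(\R^n)$ is supported in $\overline\Omega$, so \eqref{scat} reads
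\[
(\Delta+k^2N^2)u^s=-k^2(N^2-1)1_\Omega v_h .
\]
Having compact support, $u^s$ is obtained from the right-hand side by the outgoing free resolvent at wave number $kN$. The cut-off free resolvent is polynomially bounded. Therefore $u=v_h+u^s$ is tempered in $L^2(\Omega)$.

The function $u$ solves $(\Delta+k^2N^2)u=0$ in $\Omega$ and has the same Cauchy data as $v_h$. With $e_\theta=e^{-iN\langle\theta,x\rangle/h}$, Green's formula gives
\[
\int_\Omega u\,[\Delta,\psi]e_\theta\,dx-\int_\Gamma v_h(\partial_\nu\psi)e_\theta\,dS
=-\frac ih\int_\Gamma\psi\big(N\langle\theta,\nu\rangle v_h-ih\partial_\nu v_h\big)e_\theta\,dS .
\]
The left-hand side is the value on $e_\theta$ of a tempered family of distributions supported in $\overline\Omega\cap\supp\nabla\psi$. Now apply Lemma \ref{ltransfer}(a).
\epf

\section{Scattering Geometry}\label{sgeom}

\subsection{Refraction Relation}\label{srefr}

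Let $x\in\Gamma$ be close to $Z$, and put $\rho=(N^2-|p|^2)^{1/2}$. Since $c^2=1-|p|^2$, we have
\begin{equation}\label{rhoc}
(\rho+c)(\rho-c)=N^2-1\neq0 .
\end{equation}
To the point $(x,\epsilon p(x))\in\Lambda_\epsilon$ correspond two interior rays through $x$, one departing from the boundary and one arriving at it. Their momenta $\xi=N\theta$ are
\[
\xi^{\rm dep}=\epsilon p-\rho\nu=\epsilon\nabla\varphi-(\rho+\epsilon c)\nu,\qquad
\xi^{\rm arr}=\epsilon p+\rho\nu=\epsilon\nabla\varphi+(\rho-\epsilon c)\nu .
\]
Let $K(x)=\omega$ in the first case of \eqref{phase}, and $K(x)=x-z$ in the second. The quantity
\[
L([x,\theta])=|K(x)\wedge N\theta|
\]
does not depend on the choice of $x$ on the line. In the second case it is the angular momentum about $z$.

\begin{Lem}\label{lweight}
On each of the two rays associated to $(x,\epsilon p(x))$ we have
\[
L^2\,\big(\langle\xi,\nu\rangle+\epsilon c\big)^2=(N^2-1)^2|K|^2|p|^2 .
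\]
Moreover, $L=0$ on either ray if and only if $p(x)=0$.
\end{Lem}

\pf
We have $K\wedge\nabla\varphi=0$ and $|K\wedge\nu|=|K||p|$. On the departing ray, $L=|\rho+\epsilon c||K||p|$ and $|\langle\xi,\nu\rangle+\epsilon c|=|\rho-\epsilon c|$. On the arriving ray the factors $|\rho\pm\epsilon c|$ are exchanged. Both claims now follow from \eqref{rhoc}.
\epf

A \emph{normal chord} is a pair $x_0,y_0\in Z$ such that
\[
y_0=x_0+t_0\theta_0,\qquad t_0>0,\qquad \nu(x_0)=-\theta_0,\qquad\nu(y_0)=\theta_0 .
\]
For $(x,\zeta)\in T^*\Gamma$ near $(x_0,0)$, follow the line from $x$ with momentum $\xi=\zeta-(N^2-|\zeta|^2)^{1/2}\nu(x)$ to its intersection $y$ with $\Gamma$ near $y_0$, and put $\B(x,\zeta)=(y,\xi^\top)$. Any intersections with $\Gamma$ on the way are ignored. We define $\B$ near $(y_0,0)$ in the same manner. Then $\B$ is a local diffeomorphism which exchanges $(x_0,0)$ and $(y_0,0)$, and $\iota\B\iota=\B^{-1}$.

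\subsection{Rigidity Near a Normal Chord}

Let $\Lambda^*$ be the set of points $(x,\zeta)\in\Lambda_+\cup\Lambda_-$ with $\zeta\neq0$.

\begin{Prop}\label{prigid}
Let $x_0,y_0$ be a normal chord. Suppose that, on a neighbourhood of $\{(x_0,0),(y_0,0)\}$, there is a finite Borel measure $m$ such that
\begin{enumerate}[(i)]
\item $m$ is concentrated on $\Lambda^*$ and gives positive mass to every non-empty relatively open subset of $\Lambda^*$;
\item $m(\B W)=m(W)$ for all Borel sets $W$ sufficiently close to these two points.
\end{enumerate}
Then $p=0$ in a neighbourhood of $x_0$.
\end{Prop}

Invariance of the set $\Lambda^*$ alone would not suffice. For $N>1$, take an ellipse of eccentricity $1/N$ with major axis parallel to $\omega$. Then $\Lambda_+\cup\Lambda_-$ describes the rays through the foci, and so it is invariant.

\pf
{\it Step 1. Coordinates.}
We label the gradient lines of $\varphi$ near the chord by a small parameter $w\in\R^{n-1}$. Let $x(w)$ and $y(w)$ be their intersections with $\Gamma$ near $x_0$ and $y_0$. The numbers $c(x_0)$ and $c(y_0)$ are equal to $\pm1$. We set
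\begin{gather*}
\Phi(w)=c(x_0)\big(\varphi(x(w))-\varphi(x_0)\big),\qquad
\Psi(w)=c(y_0)\big(\varphi(y(w))-\varphi(y_0)\big),\\
D(w,w')=|x(w)-y(w')|-t_0-\Phi(w)-\Psi(w').
\end{gather*}

In the plane case we take $w\in\theta_0^\perp$, and write $x(w)=w+s\theta_0$ and $y(w')=w'+s'\theta_0$. Then
\[
|x-y|^2=(s'-s)^2+|w-w'|^2 .
\]
In the spherical case we take normal coordinates $e(w)$ on $\Sp$ at $\theta_0$, and write $x(w)=z+se(w)$ and $y(w')=z+s'e(w')$. The real numbers $s$ and $s'$ are non-zero because $z\notin\Gamma$, and
\[
|x-y|^2=(s'-s)^2+ss'|e(w)-e(w')|^2 .
\]
In both cases $s'-s=t_0+\Phi(w)+\Psi(w')$. It follows that
\begin{equation}\label{D}
D(w,w')=\tfrac12\big\langle G(w,w')(w-w'),w-w'\big\rangle,\qquad G(0,0)=\gamma I,\quad\gamma\neq0,
\end{equation}
with $G$ smooth. Indeed $\gamma=1/t_0$ in the plane case, and $\gamma=s(0)s'(0)/t_0$ in the spherical case. The gradients of $\Phi$ and $\Psi$ vanish at $0$. We denote their Hessians at $0$ by $A$ and $B$. We must show that $\nabla\Phi=0$ near $0$.

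Put $\kappa_\pm=1\pm1/N$, so that $0<|\kappa_-|<|\kappa_+|$. We give the point $(x,\epsilon p(x))\in\Lambda^*$ the \emph{label} $\epsilon\sgn c(x)$. The segment from $x$ to $y$ has tangential momenta $\epsilon p(x)$ at $x$ and $\epsilon'p(y)$ at $y$ exactly when $(x,y)$ is a critical point of $N|x-y|+\epsilon\varphi(x)-\epsilon'\varphi(y)$ on $\Gamma\times\Gamma$. Hence $\B$ maps the point over $x(w)$ with label $\sigma$ to the point over $y(w')$ with label $-\sigma'$ if and only if
\begin{equation}\label{crit}
\partial_wD+\kappa_\sigma\nabla\Phi(w)=0,\qquad \partial_{w'}D+\kappa_{\sigma'}\nabla\Psi(w')=0 .
\end{equation}
The same equations say that $\B$ maps the point over $y(w')$ with label $\sigma'$ to the point over $x(w)$ with label $-\sigma$. The situation is thus symmetric in $x_0$ and $y_0$.

By \eqref{D}, the first equation in \eqref{crit} has a unique small solution $w'=\beta_\sigma(w)$, which is smooth in $w$. Writing $P=\nabla\Phi(w)$, we have
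\begin{equation}\label{move}
\gamma(w'-w)=\kappa_\sigma P+\Oh(|w||P|).
\end{equation}
By (i) and (ii), $\B$ maps the points of $\Lambda^*$ near the chord into $\supp m\subset\Lambda_+\cup\Lambda_-$. So if $P\neq0$, the second equation in \eqref{crit} holds at $w'=\beta_\sigma(w)$ for some $\sigma'$. It gives
\begin{equation}\label{ratio}
\kappa_{\sigma'}\nabla\Psi(w')=-\kappa_\sigma P+\Oh(|w||P|).
\end{equation}
In particular $\nabla\Psi(w')\neq0$. Therefore $\sigma'$ is unique, and it is locally constant on $\{\nabla\Phi\neq0\}$. We call the segment $(w,w')$ \emph{even} if $\sigma'=\sigma$ and \emph{odd} if $\sigma'=-\sigma$.

\medskip
{\it Step 2. We have $A=0$ if and only if $B=0$, and the matrices $\gamma+\kappa_\pm A$, $\gamma+\kappa_\pm B$ are invertible.}
Suppose that $A\neq0$. Then $\{\nabla\Phi\neq0\}$ is dense near $0$. Fix $\sigma$, and let $E_{\sigma'}(w)$ be the left-hand side of the second equation in \eqref{crit}, evaluated at $w'=\beta_\sigma(w)$. Then $E_\pm(0)=0$, and $|E_+|^2|E_-|^2$ vanishes identically near $0$. Its quartic Taylor term is $|dE_+(0)w|^2|dE_-(0)w|^2$, so $dE_{\sigma'}(0)=0$ for some $\sigma'$. Since $d\beta_\sigma(0)=1+\kappa_\sigma A/\gamma$, this means that
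\begin{equation}\label{lin}
(\gamma+\kappa_{\sigma'}B)(\gamma+\kappa_\sigma A)=\gamma^2 .
\end{equation}
Hence $\gamma+\kappa_\sigma A$ is invertible and $B\neq0$. The symmetric argument applies when $B\neq0$. If $A=B=0$ there is nothing to prove.

\medskip
{\it Step 3. The two segments issuing from a point have the same parity.}
Let $P\neq0$. We have
\[
\nabla\Psi(w')=\nabla\Psi(w)+B(w'-w)+\Oh(|w||P|).
\]
Together with \eqref{move} and \eqref{ratio} this gives, for both signs $\sigma$,
\begin{equation}\label{star}
\nabla\Psi(w)=-\frac{\kappa_\sigma}{\gamma\kappa_{\sigma'}}(\gamma+\kappa_{\sigma'}B)P+\Oh(|w||P|).
\end{equation}
Suppose that $\sigma'$ were the same for $\sigma=+$ and $\sigma=-$. Subtraction would give $(\gamma+\kappa_{\sigma'}B)P=\Oh(|w||P|)$, which is impossible for small $w$ by Step 2. So the two segments are both even or both odd. The same holds near $y_0$. We may therefore speak of even and odd points of $\Lambda^*$. Near the chord, $\B$ maps odd points to odd points and preserves their labels.

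\medskip
{\it Step 4. There are no odd points near the chord.}
On $\Lambda^*$ let $Q$ denote $|\nabla\Phi(w)|$ over $x(w)$, and $|\nabla\Psi(w)|$ over $y(w)$. Fix $\vartheta$ with $|\kappa_-/\kappa_+|<\vartheta<1$. By \eqref{move}, \eqref{ratio} and their symmetric versions, there are $C,\delta>0$ such that
\[
Q\circ\B\leq\vartheta Q,\qquad |w\circ\B-w|\leq CQ
\]
at all odd points with label $-$ and $|w|<\delta$. Let $W$ be the set of those points for which
\[
|w|+\frac{C}{1-\vartheta}\,Q<\delta .
\]
If $\delta$ is small, then $W$ is relatively open in $\Lambda^*$ and $\B W\subset W$. On $\B^jW$ we have $0<Q\leq\vartheta^j\delta/C$. Since $m$ is finite, (ii) gives
\[
m(W)=m(\B^jW)\leq m\{0<Q\leq\vartheta^j\delta/C\}\to0\qquad\text{as }j\to\infty .
\]
By (i), $W$ is empty. Hence all points of $\Lambda^*$ over small $w$ are even.

\medskip
{\it Step 5. Conclusion.}
Suppose that $A\neq0$. By Step 4 and density, $E_\sigma$ vanishes identically, so \eqref{lin} holds with $\sigma'=\sigma$ for both signs. That is,
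\[
\gamma(A+B)+\kappa_\pm BA=0 .
\]
Then $BA=0$ and $B=-A$, so $A^2=0$. This is impossible for a non-zero symmetric matrix. Thus $A=B=0$.

Now \eqref{star} reads
\begin{equation}\label{opp}
\nabla\Psi(w)=-P+\Oh(|w||P|)\qquad\text{when }P\neq0 .
\end{equation}
The symmetric statement shows that $\nabla\Psi(w)\neq0$ implies $P\neq0$. So if $P=0$, then $\beta_\sigma(w)=w$ and $\nabla\Psi(w)=0$. It follows that, for all small $w$ and both $\sigma$, the point $(w,\beta_\sigma(w))$ is critical for the function
\[
D(w,w')+\kappa_\sigma\big(\Phi(w)+\Psi(w')\big).
\]
This function is then constant on the graph of $\beta_\sigma$, and its value there is $0$. On that graph, \eqref{D}, \eqref{move} and \eqref{opp} give
\begin{gather*}
D(w,w')=\frac{\kappa_\sigma^2}{2\gamma}|P|^2+\Oh(|w||P|^2),\\
\Psi(w')=\Psi(w)-\frac{\kappa_\sigma}{\gamma}|P|^2+\Oh(|w||P|^2).
\end{gather*}
Therefore
\[
\Phi(w)+\Psi(w)=\frac{\kappa_\sigma}{2\gamma}|P|^2+\Oh(|w||P|^2),\qquad\sigma=\pm .
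\]
Subtracting the two equations, we obtain $|P|^2=\Oh(|w||P|^2)$. Hence $P=0$ for all small $w$.
\epf

\section{Proof of Main Theorem}\label{sproof}

\noindent{\it Proof:}\;
We show that $Z$ is open in $\Gamma$. Suppose, to the contrary, that $x_0\in Z$ is a limit of points at which $p\neq0$. Put $\theta_0=-\nu(x_0)$, and let $\ell_\pm=[x_0,\pm\theta_0]$ be the two orientations of the normal line at $x_0$. At each point of $\Gamma$ on this line we have $\nabla\varphi=\pm\theta_0$. Such a point therefore belongs to $Z$ exactly when the line is normal to $\Gamma$ there.

We first isolate one chord. Let
\[
t_0=\inf\{t>0:x_0+t\theta_0\notin\overline\Omega\}>0,\qquad y_0=x_0+t_0\theta_0\in\Gamma .
\]
The line is tangent to $\Gamma$ at any boundary point strictly between $x_0$ and $y_0$. Choose $t_1<0$ and $t_2>t_0$, close to $0$ and $t_0$, such that the points $x_0+t_1\theta_0$ and $x_0+t_2\theta_0$ lie outside $\overline\Omega$. We can arrange that the segment $I$ between them contains no point of $Z$ other than $x_0$ and possibly $y_0$. Indeed, if $y_0\in Z$ it is an isolated intersection of the line with $\Gamma$, and otherwise we use that $Z$ is closed.

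Take $\psi\in C_c^\infty(\R^n)$ equal to $1$ near $I$, with $\supp\psi\cap\overline\Omega\cap\ell_+\subset I$. By Lemma \ref{llocal},
\begin{equation}\label{nowf}
\ell_\pm\notin WF_h(\A_{\psi|_\Gamma}).
\end{equation}

Write $\psi|_\Gamma=\chi_x+\chi_y+\chi'$. Here $\chi_x$ has small support and equals $1$ near $x_0$. The function $\chi_y$ has the same properties at $y_0$ if $y_0\in Z$, and is zero otherwise. At a point of $\supp\chi'$ on the line we have $\theta_0^\top\neq0$ and $p=\pm\theta_0^\top$. As $N\neq1$, neither of $\pm N\theta_0^\top$ equals $p$ or $-p$. By Assumption \ref{a1} and Lemma \ref{ltransfer}(b), $\ell_\pm\notin WF_h(\A_{\chi'})$. With \eqref{nowf} this gives
\begin{equation}\label{cancel}
\A_{\chi_x}=-\A_{\chi_y}+\Oh(h^\infty)\quad\text{microlocally in a neighbourhood $\mathcal U$ of }\{\ell_+,\ell_-\}.
\end{equation}

We now compare the semi-classical measures of the two sides. We shrink $\mathcal U$ so that each of its lines meets $\supp\chi_x$ in exactly one point, at which $\chi_x=1$, and similarly for $\chi_y$ if $y_0\in Z$. For $\theta$ near $\theta_0$ or near $-\theta_0$, Assumption \ref{a2} and \eqref{ampl} give
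\[
\A_{\chi_x}=T_{b_+}f_++T_{b_-}f_-+o_{L^2}(1),\qquad b_\epsilon=\chi_x\,\big(N\langle\theta,\nu\rangle+\epsilon c\big),
\]
where we suppress a cut-off in $\theta$. In $\mathcal U$, the wave front set of $T_{b_\epsilon}f_\epsilon$ consists of rays associated to points of $\Lambda_\epsilon$. By Lemma \ref{lweight}, the wave front sets for $\epsilon=+$ and $\epsilon=-$ are disjoint in $\mathcal U\cap\{L\neq0\}$. So on this open set the cross terms do not contribute. By Lemma \ref{ltransfer}(c), the measure of $\A_{\chi_x}$ there is the image of
\[
\sum_{\epsilon=\pm}\frac{N\big(\langle\xi,\nu\rangle+\epsilon c\big)^2}{\rho}\,\mu_\epsilon
\]
under the map which assigns to a point of $T^*\Gamma$ its departing ray, near $\ell_+$, or its arriving ray, near $\ell_-$.

Multiply this measure by $L^2$. By Lemma \ref{lweight}, for either orientation the result is the image of $N(N^2-1)^2m_0$, where
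\[
m_0=\frac{|K|^2|p|^2}{\rho}\,(\mu_++\mu_-).
\]
The measure $m_0$ does not vanish in any neighbourhood of $(x_0,0)$. This follows from Assumption \ref{a2}, because points with $p\neq0$ accumulate at $x_0$. By \eqref{cancel}, $\chi_y$ cannot be zero. Thus $y_0\in Z$, and $x_0,y_0$ is a normal chord.

We define $m_0$ near $(y_0,0)$ by the same formula. The computation above applies to $\A_{\chi_y}$, with departing and arriving rays exchanged. Hence \eqref{cancel} near $\ell_+$ says that $\B$ carries $m_0$ near $(x_0,0)$ to $m_0$ near $(y_0,0)$. Near $\ell_-$ it says that $\B$ carries $m_0$ near $(y_0,0)$ to $m_0$ near $(x_0,0)$.

Since $\iota\B\iota=\B^{-1}$, the measure $m=m_0+\iota_*m_0$ satisfies condition (ii) of Proposition \ref{prigid}. It is finite and concentrated on $\Lambda^*$. Let $O$ be a non-empty open subset of $\{p\neq0\}$ near $x_0$ or $y_0$. The part of either $\Lambda_+$ or $\Lambda_-$ over $O$ has $m$-measure equal to the total $m_0$-measure over $O$, which is positive by Assumption \ref{a2}. So condition (i) holds as well. Proposition \ref{prigid} gives $p=0$ near $x_0$, a contradiction.

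Thus $Z$ is open and closed in $\Gamma$. Each component of $\Gamma$ is compact, and so contains a critical point of $\varphi|_\Gamma$. Hence $\varphi$ is constant on each component. A closed compact hypersurface cannot lie in a hyperplane. Therefore $\varphi=|x-z|$, and each component of $\Gamma$ is a sphere with centre $z$. Since $\R^n\setminus\overline\Omega$ is connected, there is only one such sphere.
\epf

\section{Applications}\label{sappl}

\subsection{Plane Waves and Point Sources}

\begin{Th}\label{tplane}
Let $\Gamma$ be Lipschitz.
\begin{enumerate}[(a)]
\item There are only finitely many $k>0$ for which some plane wave $e^{ik\langle\omega,x\rangle}$, $\omega\in\Sp$, is non-scattering.
\item The same holds for the outgoing fundamental solutions whose poles lie in a given compact subset of $\R^n\setminus\overline\Omega$.
\end{enumerate}
\end{Th}

\pf
Suppose that there are infinitely many such $k$. By (D) we can choose a sequence $k=1/h\to\infty$. The waves in question have no zeros on $\Gamma$, so $\Gamma$ is real analytic by (R).

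We pass to a subsequence along which the directions converge to some $\omega$, or the poles converge to some $z\notin\overline\Omega$. After multiplication by a constant depending on $h$, we have $v_h=a_he^{i\varphi_h/h}$ near $\overline\Omega$. Here $\varphi_h\to\varphi$ and $a_h\to a$ in $C^\infty$, with $\varphi$ as in \eqref{phase}. In case (a), $a=1$. In case (b), $a=|x-z|^{-(n-1)/2}$, by the asymptotics of the Hankel function.

Both assumptions hold with $f_+=v_h|_\Gamma$ and $f_-=0$. The measure $\mu_+$ is the lift of $|a|^2dS$ to $\Lambda_+$. By the Main Theorem we are in case (b) and $z\in\Omega$, which is a contradiction.
\epf

\subsection{Herglotz Waves}

\begin{Th}\label{therg}
Suppose that $0\notin\Gamma$. Let $k_j\to\infty$, and let $g_j\in L^2(\Sp)$ have norm one. Assume that
\begin{enumerate}[(i)]
\item for every $\delta>0$, the part of $g_j$ made of spherical harmonics of degree greater than $\delta k_j$ has norm $\Oh(k_j^{-\infty})$;
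\item $|g_j|^2d\theta$ converges weakly to a measure $\mu$ with $\supp\mu\cup(-\supp\mu)=\Sp$.
\end{enumerate}
If the Herglotz wave with density $g_j$ and wave number $k_j$ is non-scattering for every $j$, then $\Omega$ is a ball centred at the origin.

In particular, let $g\in C^\infty(\Sp)$ satisfy $\supp g\cup(-\supp g)=\Sp$. Unless $\Omega$ is a ball centred at the origin, the wave \eqref{herg} is non-scattering for at most finitely many $k$.
\end{Th}

\pf
Put $h=1/k_j$, $g=g_j$ and $\varphi=|x|$. In this proof we use $\E$ and Lemma \ref{ltransfer} with $N=1$, and we normalize the Herglotz wave as $v_h=\E^*g$.

By (i), $WF_h(g)$ lies in the zero section of $T^*\Sp$, which is the set of lines through the origin. By (i) and (ii), the semi-classical measure of $g$ is $\mu$, placed on the zero section. A line through the origin and a point $x\in\Gamma$ has direction $\pm x/|x|=\pm\nabla\varphi(x)$. The derivatives of $v_h$ have the same form as $v_h$, with $g$ replaced by $ih^{-1}\theta_lg$. So Assumption \ref{a1} follows from Lemma \ref{ltransfer}(b).

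Let $x_0\in Z$. The directions $\pm x_0/|x_0|$ are normal to $\Gamma$ at $x_0$. Choose cut-offs $\chi_\pm$ on $\Sp$ with small supports, equal to $1$ near these two directions, and put
\[
f_\pm=\big(\E^*(\chi_\pm g)\big)|_\Gamma .
\]
By Lemma \ref{ltransfer}(b), the remaining part of $g$ contributes $\Oh(h^\infty)$ to the Cauchy data on a small neighbourhood $\Gamma_0$ of $x_0$. We absorb its contribution to $v_h$ into $f_+$.

By Lemma \ref{ltransfer}(b) and (c), $f_\pm$ is bounded in $L^2(\Gamma_0)$ and has wave front set in $\Lambda_\pm$. Its semi-classical measure projects to $|c|^{-1}$ times the pull-back of $\mu$ under the local diffeomorphism $x\mapsto\pm x/|x|$. By (ii), the sum of the two projections gives positive mass to every non-empty open subset of $\Gamma_0$.

Finally, on $\Gamma_0$,
\[
-ih\partial_\nu\E^*(\chi_\pm g)\mp c\,\E^*(\chi_\pm g)=T_b^*g,\qquad b=\big(\langle\theta,\nu\rangle\mp c\big)\chi_\pm,
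\]
up to a cut-off in $x$. The function $b$ vanishes when $\theta=\pm x/|x|$. Since $T_bT_b^*$ is a compactly microlocalized pseudodifferential operator whose principal symbol vanishes on the zero section, $\|T_b^*g\|_{L^2}\to0$. Thus Assumption \ref{a2} holds, and the first statement follows from the Main Theorem.

A fixed smooth density, normalized in $L^2$, satisfies (i), and it satisfies (ii) with $\mu=|g|^2d\theta$. By (D), an infinite set of non-scattering wave numbers is unbounded. This proves the second statement.
\epf

The support condition holds for every non-zero real analytic density, and in particular for spherical harmonics. For these densities the ball centred at the origin is a true exception, by the example in Section \ref{ssurvey}.

\subsection{Zeros of the Fourier Transform of an Indicator Function}

The Pompeiu problem concerns spheres centred at the origin on which $\widehat{1_\Omega}$ vanishes, and a ball has infinitely many of them. For spheres of fixed non-zero eccentricity there is no such exception.

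\begin{Th}
Let $\Gamma$ be Lipschitz. There are only finitely many $k>0$ for which $\widehat{1_\Omega}$ vanishes on some sphere $\{\xi:|\xi+k\omega|=Nk\}$ with $\omega\in\Sp$.
\end{Th}

\pf
Let $v=e^{ik\langle\omega,x\rangle}$, and let $u^s$ be the outgoing solution of
\[
(\Delta+k^2N^2)u^s=-k^2(N^2-1)1_\Omega v .
\]
Its far field in the direction $\theta$ is a multiple of $\widehat{1_\Omega}(Nk\theta-k\omega)$. If this vanishes for all $\theta$, then $u^s=0$ outside $\Omega$, by Rellich's lemma and unique continuation. In that case $u^s$ solves \eqref{scat}, so $v$ is non-scattering. The assertion now follows from Theorem \ref{tplane}.
\epf

\begin{thebibliography}{99}

\bibitem{Al} I. Alexandrova, Structure of the semi-classical amplitude for general scattering relations, {\it Comm. Partial Differential Equations} 30 (2005).

\bibitem{Be} C. A. Berenstein, An inverse spectral theorem and its relation to the Pompeiu problem, {\it J. Analyse Math.} 37 (1980).

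\bibitem{BY} C. A. Berenstein and P. Yang, An inverse Neumann problem, {\it J. Reine Angew. Math.} 382 (1987).

\bibitem{BPS} E. Bl{\aa}sten, L. P\"aiv\"arinta and J. Sylvester, Corners always scatter, {\it Comm. Math. Phys.} 331 (2014).

\bibitem{CCH} F. Cakoni, D. Colton and H. Haddar, {\it Inverse Scattering Theory and Transmission Eigenvalues}, 2nd ed., SIAM, 2022.

\bibitem{CV1} F. Cakoni and M. S. Vogelius, Singularities almost always scatter: regularity results for non-scattering inhomogeneities, {\it Comm. Pure Appl. Math.} 76 (2023).

\bibitem{CV2} F. Cakoni and M. S. Vogelius, Transmission eigenvalues and non-scattering, arXiv:2602.06250.

\bibitem{CM} D. Colton and P. Monk, The inverse scattering problem for time-harmonic acoustic waves in an inhomogeneous medium, {\it Quart. J. Mech. Appl. Math.} 41 (1988).

\bibitem{GL} P. G\'erard and E. Leichtnam, Ergodic properties of eigenfunctions for the Dirichlet problem, {\it Duke Math. J.} 71 (1993).

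\bibitem{HV} N. Hovsepyan and M. S. Vogelius, Scattering from analytic and piecewise analytic inhomogeneities, preprint.

\bibitem{SS} M. Salo and H. Shahgholian, Free boundary methods and non-scattering phenomena, {\it Res. Math. Sci.} 8 (2021).

\bibitem{VX1} M. S. Vogelius and J. Xiao, Finiteness results concerning nonscattering wave numbers for incident plane and Herglotz waves, {\it SIAM J. Math. Anal.} 53 (2021).

\bibitem{VX2} M. S. Vogelius and J. Xiao, Finiteness results for non-scattering Herglotz waves: the case of inhomogeneities obtained by very general perturbations of disks, preprint.

\bibitem{Zw} M. Zworski, {\it Semiclassical Analysis}, Graduate Studies in Mathematics 138, AMS, 2012.

\end{thebibliography}

\end{document}
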